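# Exact simulation of the Brownian signature in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the iterated Stratonovich integrals of time and $d$-dimensional Brownian motion, up to any fixed depth, can be sampled exactly in expected time polynomial in $d$. Consequently, SDEs with smooth bounded coefficients, however degenerate or non-commutative, can be solved to any strong order at a cost linear in the number of steps. For Lévy area we give a separate, fully explicit sampler with expected cost $O(d^5)$. Given a solver for one deterministic ODE, the general sampler also yields a Brownian tree of exact signatures. On this tree, adaptive solvers converge at a high rate even if they look ahead or skip.

## 1. Introduction

Let $W$ be a $d$-dimensional Brownian motion and put $W^0_t=t$. For a word $w=i_1\cdots i_k$ in the letters $0,\dots,d$, let
$$S^w_{s,t}=\int_{s<t_1<\dots<t_k<t}\circ\, dW^{i_1}_{t_1}\cdots\circ dW^{i_k}_{t_k}.$$
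The family $S_{s,t}=(S^w_{s,t})_{|w|\le N}$ is the *signature* of depth $N$. It is the random input to high-order strong schemes for
$$dy_t=\sum_{i=0}^d f_i(y_t)\circ dW^i_t,\qquad t\in[0,1].\tag{1.1}$$
The first obstacle to sampling it is the Lévy area $A^{ij}=\frac12(S^{ij}_{0,1}-S^{ji}_{0,1})$, $1\le i,j\le d$.

Gaines and Lyons [GL97] showed that accurate Lévy areas make adaptive solvers converge. Because these areas are expensive, Foster and Jelinčič [FJ] studied solvers that omit them. Their convergence theorem has no rate and needs a "no-skip" condition on the step-size controller. They show that skipping can lead to a wrong limit. Here we address the underlying problem of generating the integrals.

### Previous results

- **Barriers.** Schemes that use only increments have strong order at most $1/2$ in general [CC]. The same barrier holds for approximating Lévy area from Gaussian linear functionals of the path [Di].
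- **Exact area.** Gaines and Lyons [GL94] generate $(W_1,A)$ for $d=2$. The case $d\ge3$ is recorded as unsolved in [FL, FH]. Dela Cruz and Oberhauser [DO] recently found the density of $A$ in every dimension, and note that their results do not give joint samples of $(W_1,A)$. I know of no exact sampler with finite expected cost for depth $N\ge3$ and $d\ge2$.
- **Approximate area.** Series approximations [KPW], with tail corrections [Wi, MR], let the Milstein scheme reach strong error $\varepsilon$ at cost $O(\varepsilon^{-3/2})$.
- **Coupling.** Davie [Da] obtains Wasserstein order one and higher for nondegenerate diffusions. Without nondegeneracy, the best orders I know are $1$ [Da] and $1-\epsilon$ [FL].
- **Exact diffusions.** The sampler of Blanchet and Zhang [BZ] has infinite expected cost. Blanchet, Jin and Liu [BJL] recently achieved finite expected cost for uniformly elliptic diffusions with bounded coefficients. The signature lies outside that class: it is a degenerate diffusion with $d$ noises and of order $d^N$ coordinates.

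### New results

We use the real-number model. Arithmetic, comparisons, integer parts, $\sqrt{\cdot}$, $\exp$, $\log$, and uniform or normal variates each cost one unit.

**Theorem 1 (exact signature).** For every $N$ there are a constant $C_N$ and an algorithm which, given $d$, returns an exact sample of the depth-$N$ signature $S_{0,1}$ at expected cost at most $(2d)^{C_N}$.

**Theorem 2 (exact Lévy area).** For $d\ge2$ and $x\in\mathbb R^d$, the algorithm of Section 2 samples $A$ exactly, conditionally on $W_1=x$. Its expected cost is $O(d^4(d+|x|^2))$.

**Theorem 3 (exact Brownian tree).** Allow one further operation: evaluating the solution of the deterministic ODE (5.2), whose right-hand side is an explicit rational function. Then there are a data structure and a Brownian motion $W$ with the following properties.

- The structure first reveals $S_{0,1}$.
- A *split* of a revealed dyadic interval reveals the signatures of $W$ on its two halves.
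- $W$ does not depend on which splits are requested.
- Conditionally on everything revealed so far, each split has expected cost at most $(2d)^{C_N}$.

**Corollary 4.** Let the $f_i$ be smooth and bounded, with bounded derivatives of all orders.

1. For every $\delta>0$, (1.1) can be solved with root-mean-square error $\varepsilon$, uniformly over the time grid, at expected cost $O(\varepsilon^{-\delta})$. Evaluations of the $f_i$ and their derivatives count as one unit.
2. Let $N\ge2$ and $\alpha\in(\frac13,\frac12)$. Run the step-$N$ Taylor scheme on the tree of Theorem 3. There is an almost surely finite $C$ such that
$$\max_k|Y_k-y_{t_k}|\le C\sum_k(t_{k+1}-t_k)^{\alpha(N+1)}$$
simultaneously for all partitions with dyadic points, however they are chosen.

The exponent $C_N$ is large, so Theorems 1 and 3 are complexity results. The algorithm of Theorem 2 has no unspecified constants. Only Theorem 3 and Corollary 4(2) use the ODE operation. Rounding errors are not analysed.

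### Method

We start from a piecewise linear path and replace it by Brownian motion one small cell at a time. Inserting a bridge or its reversal changes the signature by opposite amounts to first order. Either change can be offset by moving a reserve of Gaussian increments. The key step, Lemma 9, shows that with suitable cutoffs each replacement adds a *positive* measure of small mass. The law of the signature is therefore an explicit measure plus small positive corrections. The corrections involve Brownian signatures again, and we sample them by a subcritical recursion.

Several ingredients are borrowed. Cell-by-cell replacement is Lindeberg's device, and moving Gaussian coordinates to offset a perturbation is the basis of Malliavin calculus. Antithetic reversal comes from [GS]. Chen's identity is used as a distributional fixed-point equation in [J+]. Subcritical recursion and Huber's Bernoulli factory [Hu] also appear in [BJL], applied there to parametrix expansions.

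## 2. Lévy area: proof of Theorem 2

The notation in this section is local to it. Put $m=d-1$, $\rho=d+2|x|^2$ and $u\wedge z=uz^\top-zu^\top$. Identify skew matrices with $\mathbb R^{d(d-1)/2}$ through their entries above the diagonal.

Given $W_1=x$, the Fourier expansion [KPW, Wi] reads
$$2\pi A\overset{d}{=}\sum_{k\ge1}k^{-1}U_k\wedge Z_k,\tag{2.1}$$
where $U_k\sim N(\sqrt2x,I)$ and $Z_k\sim N(0,I)$ are all independent. We show that an independent Gaussian term can absorb all but finitely many terms of this series exactly.

Fix $\lambda>0$ and let $\gamma=N(0,\lambda I)$ on skew matrices. Set
$$p_k(u)=\Big(1+\frac{|u|^2}{\lambda k^2}\Big)^{-m/2}.$$
For $u\neq0$ define a law $R_{k,u}$ as follows. Draw $G\sim\gamma$. Its component in the $m$-dimensional space $u\wedge\mathbb R^d$ is $|u|^{-2}u\wedge G^\top u$. Rescale this component to have length $\sqrt\lambda\,\sigma\chi$, where $\chi^2\sim\chi^2_{m+2}$ and $\sigma^m\sim\mathrm{Unif}[1,1/p_k(u)]$ are drawn independently.

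**Lemma 5.** $\gamma*\mathrm{Law}(k^{-1}u\wedge Z_k)=p_k(u)\,\gamma+(1-p_k(u))\,R_{k,u}$.

*Proof.* The left side is Gaussian. Its variance is $\lambda p_k(u)^{-2/m}$ on $u\wedge\mathbb R^d$ and $\lambda$ on the orthogonal complement. By the beta–gamma identity, the length of a standard normal vector in $\mathbb R^m$ is distributed as $\chi\,\Upsilon^{1/m}$, with $\Upsilon$ uniform on $[0,1]$. So the component in $u\wedge\mathbb R^d$ has length $\sqrt\lambda\sigma\chi$, with $\sigma^m$ uniform on $[0,1/p_k(u)]$. Now condition on whether $\sigma\le1$. ∎

Fix an integer $n\ge2$ and take $\lambda=m\rho/(2n)$. Then
$$1-p_k(u)\le\frac{m|u|^2}{2\lambda k^2}=\frac{n}{k^2}\cdot\frac{|u|^2}{\rho}.\tag{2.2}$$
Independently for each $k>n$, call $k$ a *jump* with probability $1-p_k(U_k)$. Since $\mathbb E|U_k|^2=\rho$, there are finitely many jumps.

For $n\le K\le\infty$, let $J$ be the largest jump in $(n,K)$ and draw $R\sim R_{J,U_J}$. If there is no such jump, put $J=n$ and draw $R\sim\gamma$. Apply Lemma 5 to $k=K-1,K-2,\dots$ until the first jump. This gives
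$$G+\sum_{n<k<K}k^{-1}U_k\wedge Z_k\ \overset d=\ R+\sum_{n<k<J}k^{-1}U'_k\wedge Z'_k,\tag{2.3}$$
where $G\sim\gamma$ is independent and primes denote fresh copies. The case $K=\infty$ follows by letting $K\to\infty$.

The next routine samples $(J,R)$. Put $b_k=1-e^{-n/(k(k-1))}$. Since $1-e^{-t}\ge t/(1+t)$, we have $b_k\ge n/k^2$ for $k>n$.

**Sweep$(K)$.**

1. Draw $E\sim\mathrm{Exp}(1)$ and set $k=\lceil n/(E+n/(K-1))\rceil$, with $n/\infty=0$.
2. If $k\le n$, return $n$ and a sample of $\gamma$.
3. Draw $u$ from $\rho^{-1}|u|^2N(\sqrt2x,I)(du)$.
4. With probability $\rho(1-p_k(u))/(b_k|u|^2)$, return $k$ and a sample of $R_{k,u}$. Otherwise set $K=k$ and go to step 1.

To verify it, call $k$ a candidate if a unit-rate Poisson process has a point in $[n/k,n/(k-1))$. These events are independent and have probabilities $b_k$. Step 1 finds the largest candidate below $K$. The probability in step 4 is at most one by (2.2). An index $k$ is accepted with mark $u$ with measure $(1-p_k(u))N(\sqrt2x,I)(du)$, as required. On average there is at most one candidate above $n$.

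For step 3, write $u=Y+\sqrt2x$. Propose $Y$ from $\rho^{-1}(|Y|^2+2|x|^2)N(0,I)$, which is a mixture of $N(0,I)$ and the isotropic law with $|Y|^2\sim\chi^2_{d+2}$. Accept with probability $|u|^2/(2|Y|^2+4|x|^2)$. Each proposal succeeds with probability $1/2$.

**Algorithm.**

1. Start with $n=3d+1$. Double $n$, drawing further $U_k$, until $\Sigma_n-\lambda I$ is positive definite. Here $\Sigma_n=\sum_{k\le n}k^{-2}U_kU_k^\top$ and $\lambda=m\rho/(2n)$.
2. Factor $\Sigma_n-\lambda I=LL^\top$ and draw a standard Gaussian $d\times d$ matrix $Z$.
3. Set $(J_1,R_1)=\mathrm{Sweep}(\infty)$, and then $(J_2,R_2)=\mathrm{Sweep}(J_1)$.
4. With fresh $U_k,Z_k$, return
$$\frac1{2\pi}\Big(LZ-(LZ)^\top+R_1+R_2+\sum_{n<k<J_2}k^{-1}U_k\wedge Z_k\Big).$$

*Exactness.* The index $n$ is a stopping time, so the later terms of (2.1) keep their law. Given $U_1,\dots,U_n$, the matrix $\sum_{k\le n}k^{-1}U_kZ_k^\top$ has independent $N(0,\Sigma_n)$ columns. The sum of the first $n$ terms of (2.1) is therefore distributed as $LZ-(LZ)^\top+G_1+G_2$, with independent $G_1,G_2\sim\gamma$. Apply (2.3) with $G_1$, and then with $G_2$.

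*Cost.* The event $J_2>k$ needs a candidate above $k$ in both sweeps. Hence $\mathbb P(J_2>k\mid n)\le(n/k)^2$ for $k\ge n$, and $\mathbb E[J_2\mid n]\le3n$. This is the reason for the second sweep. The expected cost is thus $O(d^2\,\mathbb En)$.

Let $n_0=3d+1$. Then $n\le\max\{n_0,\ m\rho/\lambda_{\min}(\Sigma_{n_0})\}$. Also
$$n_0^2\,\Sigma_{n_0}\succeq\sum_{k\le n_0}(U_k-\bar U)(U_k-\bar U)^\top,$$
where $\bar U$ is the sample mean. The right side is a standard Wishart matrix with $3d$ degrees of freedom. The inverse of its least eigenvalue has mean $O(1/d)$ [HMT, Proposition 10.4]. So $\mathbb En=O(d^2\rho)$. ∎

## 3. Signatures

Fix $N\ge2$. From now on $C$ denotes constants depending only on $N$. We write $\mathrm{poly}(\cdots)$ for a bound that is polynomial in its arguments, with degree and coefficients depending only on $N$.

We work in the tensor algebra on $e_0,\dots,e_d$, truncated at word length $N$. The words are orthonormal for a norm $|\cdot|$. We identify $\mathbb R^d$ with the span of $e_1,\dots,e_d$ and use the following notation.

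- $\mathfrak g$ is the Lie algebra generated by $e_0,\dots,e_d$, and $\mathbb G=\exp\mathfrak g$.
- $\mathfrak h$ is the ideal generated by $e_1,\dots,e_d$. It consists of the elements of $\mathfrak g$ with zero coefficient of $e_0$.
- $\mathfrak n=[\mathfrak g,\mathfrak g]$.
- $\mathcal B=e^{e_0}\exp\mathfrak n$ is the set of elements of $\mathbb G$ whose first level is $e_0$.

Signatures lie in $\mathbb G$ and multiply under concatenation (Chen's identity). See [FV, Chapter 7] for this background.

Define algebra automorphisms by
$$\delta_s:\ e_0\mapsto se_0,\ e_i\mapsto\sqrt s\,e_i;\qquad T_v:\ e_0\mapsto e_0+v,\ e_i\mapsto e_i\qquad(i\ge1).$$
They correspond to Brownian scaling and to adding the drift $tv$. The *normalised bridge* of a path is obtained by subtracting its chord and rescaling to unit time. A path with duration $s$, increment $\sqrt s\,v$ and normalised bridge signature $b$ has signature $\delta_sT_vb$.

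Let $\mu$ be the law of $S_{0,1}$, and let $\nu$ be the law of the signature of a Brownian bridge. If $X\sim\mu$ has increment $x$, then $T_{-x}X\sim\nu$. Given the values of Brownian motion at finitely many times, the normalised bridges between those times are independent Brownian bridges.

Let $\bar b$ be $b$ with every word reversed. If $b$ is the signature of a bridge $B_t$, then $\bar b$ is the signature of $-B_{1-t}$. So reversal preserves $\nu$.

On $\mathbb G$ put $\|X\|=\max_{1\le|w|\le N}(|w|!\,|X_w|)^{1/|w|}$. Clearly $\|\bar X\|=\|X\|$. For $s\le1$, the definitions and the binomial theorem give
$$\|XY\|\le\|X\|+\|Y\|,\qquad\|\delta_sX\|\le\sqrt s\,\|X\|,\qquad\|T_vX\|\le(1+|v|_\infty)\|X\|.\tag{3.1}$$
A unit-time signature $X$ with increment $x$ has $\|X\|\ge\max(1,|x|_\infty)$. Hence
$$\|T_{-x}X\|\le2\|X\|^2.\tag{3.2}$$

**Lemma 6.** Let $X\sim\mu$, or let $X$ be the signature, between two grid points, of the linear interpolation of a Brownian bridge on a uniform grid of $[0,1]$. Then $\mathbb E\|X\|^k\le\mathrm{poly}(d)$, with constants depending also on $k$ but not on the grid.

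*Proof.* First interpolate Brownian motion with step $h$. At any fixed depth, the expected signature of one step is $1+y$ with $y_w=O(h)$, because the coordinates of order $\sqrt h$ are centred. A product of at most $1/h$ independent steps therefore has bounded expected coordinates.

By the shuffle identity, an even power of a coordinate is a sum of boundedly many coordinates of greater depth. So each coordinate has bounded moments. The same holds for Brownian motion itself. Now sum over words. For the bridge, apply $T_{-W_1}$, (3.1) and Cauchy–Schwarz. ∎

**Lemma 7.** There is an integer $C_1\ge1$, depending only on $N$, with the following property. Let $h\le1\le r$, $\zeta\in\mathbb R^d$, $Y\in\mathbb G$ and $b\in\mathcal B$, with $|\zeta|,\|Y\|,\|b\|\le r$. Then
$$z(b):=Y^{-1}\big(\delta_hT_\zeta\log(e^{-e_0}b)\big)Y\in\mathfrak n$$
satisfies
$$|z(b)|\le(2dr)^{C_1}h,\qquad|z(b)+z(\bar b)|\le(2dr)^{C_1}h^{3/2}.$$

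*Proof.* The first level of $\log(e^{-e_0}b)$ vanishes. Its second level is the antisymmetric part of the second level of $b$, which changes sign under reversal. The map $T_\zeta$ preserves word length, and $\delta_h$ multiplies a word of length $k$ by at most $h^{k/2}$. All other operations contribute a factor $\mathrm{poly}(d,r)$. ∎

## 4. The Gaussian reserve

Run Brownian motion on $[0,K]$ and cut it into $K$ unit *blocks*. The block increments form a standard normal vector $\xi\in(\mathbb R^d)^K$. It is independent of the bridge signatures $\beta\sim\nu^{\otimes K}$. Put
$$F(\xi,\beta)=(T_{\xi_1}\beta_1)\cdots(T_{\xi_K}\beta_K),\qquad\Phi=\delta_{1/K}F.$$
Then $\Phi(\xi,\beta)\sim\mu$.

For any $\xi$ and any $\beta\in\mathcal B^K$, define $J:\mathbb R^{Kd}\to\mathfrak h$ by $Jv=(\partial_vF)F^{-1}$, where $\partial_v$ is the derivative in $\xi$. Let $\Gamma=JJ^\top$, an operator on $\mathfrak h$, and set
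$$Q(\xi,\beta)=|\xi|^2+\sum_k|\beta_k|^2+\operatorname{tr}\Gamma^{-1}.$$
We put $Q=\infty$ where $\Gamma$ is singular.

**Lemma 8.** There is $K_0=\mathrm{poly}(d)$ such that the following holds for $K\ge K_0$, $R\ge1$ and $0<\eta<1$. For every fixed $\beta\in\mathcal B^K$ with $\max_k\|\beta_k\|\le R$,
$$\mathbb P_\xi\big(Q(\xi,\beta)>\mathrm{poly}(d,K,R,1/\eta)\big)\le\eta.$$

*Proof.* Write $J_L$ for the map $J$ formed with $L$ blocks. Write $J_L^0$ for the special case in which every $\beta_k=e^{e_0}$.

*Step 1: spanning.* Let $E_L\subset\mathfrak h$ be the span of the ranges of $J^0_L(\xi)$ over all $\xi$. These spaces increase with $L$, and
$$E_{L+1}=E_1+\sum_{x\in\mathbb R^d}e^{\operatorname{ad}(e_0+x)}E_L.$$
So they stabilise at a space $E$ that is invariant under every $e^{\operatorname{ad}(e_0+x)}$. By nilpotency, $\operatorname{ad}(e_0+x)$ is a polynomial in its exponential. Hence $E$ is invariant under every $\operatorname{ad}e_i$, and is an ideal.

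Taking $\xi=0$ shows that $E$ contains $\varphi(\operatorname{ad}e_0)e_i$ for $i\ge1$, where $\varphi(s)=(e^s-1)/s$. The inverse of $\varphi(\operatorname{ad}e_0)$ is a polynomial in $\operatorname{ad}e_0$. So $e_i\in E$, and $E=\mathfrak h$. Fix $L=L(N)$ such that $E_L=\mathfrak h$ when $d=N$.

*Step 2: a lower bound for $L$ blocks.* For a polynomial $\psi$ in $(\xi,v)$, let $[\psi]$ be the Euclidean norm of its coefficients. We claim that, for every $d$,
$$|\lambda|\le C\,[\langle\lambda,J^0_Lv\rangle]\qquad(\lambda\in\mathfrak h).\tag{4.1}$$
Decompose $\mathfrak h$ orthogonally according to the number of occurrences of each letter $1,\dots,d$. Different components produce disjoint sets of monomials. Each component involves at most $N$ of these letters, so after relabelling it is a component of the case $d=N$. In that case the map $\lambda\mapsto\langle\lambda,J_L^0v\rangle$ is injective by Step 1. This proves (4.1).

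Now let $\beta$ be general and put $\psi=\langle\lambda,J_Lv\rangle$. Write $\lambda=\sum_{k=1}^N\lambda_k$, where $\lambda_k$ is supported on words with $k$ nonzero letters.

The part of $T_x\beta_i$ with $k$ nonzero letters has degree at most $k$ in $x$. Its degree-$k$ part is that of $T_xe^{e_0}$. This property passes to products, inverses and $\partial_v$. So $\langle\lambda_k,J_Lv\rangle$ has degree at most $k$, and its degree-$k$ part is $\langle\lambda_k,J_L^0v\rangle$. Looking at the degree-$k$ part of $\psi$ and using (4.1), we get
$$|\lambda_k|\le C[\psi]+\mathrm{poly}(d,R)\sum_{k'>k}|\lambda_{k'}|.$$
Downward induction gives $|\lambda|\le\mathrm{poly}(d,R)[\psi]$.

Expansion in Hermite polynomials gives $[\psi]^2\le\mathrm{poly}(d)\,\mathbb E\psi^2$ for standard normal $(\xi,v)$. Therefore
$$\mathbb E|J_L^\top\lambda|^2\ge|\lambda|^2/\mathrm{poly}(d,R).$$

The Carbery–Wright inequality [CW] states that a nonzero polynomial $\psi$ of degree at most $k$ in Gaussian variables satisfies $\mathbb P(|\psi|\le t\,\mathbb E|\psi|)\le Ck\,t^{1/k}$, with an absolute constant $C$. Applied to $|J_L^\top\lambda|^2$ with $\lambda\ne0$, it gives
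$$\mathbb P(|J_L^\top\lambda|\le s|\lambda|)\le(\mathrm{poly}(d,R)\,s)^{1/N}.\tag{4.2}$$

*Step 3: all directions at once.* Let $\ell=\dim\mathfrak h$ and $K_0=3N\ell L$. Split the first $K_0$ blocks into $3N\ell$ groups of $L$ blocks. Put $\varrho^2=2Kd/\eta$, so that $\mathbb P(|\xi|>\varrho)\le\eta/2$.

The columns of $J$ belonging to one group are $\operatorname{Ad}(X)J_L$. Here $X$ is the product of the earlier blocks, and $J_L$ depends only on the group. If the earlier increments have norm at most $\varrho$, then $\operatorname{Ad}(X)^{-1}$ has norm at most $\mathrm{poly}(d,K,R,\varrho)$. Apply (4.2) to each group, conditionally on the earlier ones. For each unit vector $\lambda$ we obtain
$$\mathbb P(|J^\top\lambda|\le s,\ |\xi|\le\varrho)\le(Ps)^{3\ell},\qquad P=\mathrm{poly}(d,K,R,1/\eta).$$
Enlarge $P\geq 1$ so that it also bounds the operator norm of $J$ on $\{|\xi|\le\varrho\}$.

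For $s\le1$, the unit sphere of $\mathfrak h$ has an $s/(2P)$-net with at most $(6P/s)^\ell$ points. If $\lambda_{\min}(\Gamma)\le s^2/4$ and $|\xi|\le\varrho$, then some net point satisfies $|J^\top\lambda|\le s$. This event therefore has probability at most $(6P^4s^2)^\ell$. Take $s^2=\eta/(12P^4)$. ∎

## 5. A convexity lemma

Fix $\Lambda\ge2$. For $\varepsilon\ge0$ define a cutoff and a measure on $\mathbb G$ by
$$\chi_\varepsilon=(1-\varepsilon-Q/\Lambda)_+^3,\qquad m_\varepsilon(\beta)f=\mathbb E_\xi\big[\chi_\varepsilon(\xi,\beta)\,f(\Phi(\xi,\beta))\big].$$

**Lemma 9.** There is $P_0=\mathrm{poly}(d,K,\Lambda)\ge1$ with the following property. Let $0<c\le\min(1,\varepsilon)$ and $0<a\le\sqrt c/P_0$. Let $z_1,z_2\in\mathfrak n$ satisfy $|z_1|\le a$ and $|z_2|\le a^2$. Given $\beta\in\mathcal B^K$ and an index $k$, let $\beta(\theta)$ be $\beta$ with $\beta_k$ replaced by $\beta_k\exp(\theta z_1+\theta^2z_2)$.

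Then, for every bounded measurable $f$,
$$\tfrac12\sum_\pm m_{\varepsilon-c}(\beta(\pm1))f-m_\varepsilon(\beta)f=\tfrac12\,\mathbb E_{\theta,\xi}\big[H(\theta,\xi)\,f(\Phi(\xi,\beta(\theta)))\big].\tag{5.1}$$
Here $\theta$ is independent of $\xi$ and has density $1-|\theta|$ on $[-1,1]$. The function $H$ satisfies
$$0\le H\le100c.$$
It vanishes unless $Q(\xi,\beta(\theta))<\Lambda$, and it can be evaluated in $\mathrm{poly}(d,K)$ operations.

*Proof.* Evaluate all functions at $(\xi,\beta(\theta))$. Where $Q<\infty$, put
$$u=-J^\top\Gamma^{-1}\big((\partial_\theta F)F^{-1}\big),\qquad D=\partial_\theta+u\cdot\nabla_\xi,\qquad\kappa=\operatorname{div}_\xi u-\xi\cdot u.$$
Since $(\partial_\theta F)F^{-1}\in\mathfrak n\subset\mathfrak h$, the field $u$ is well defined and $DF=0$.

*Derivative bounds.* With $z=\theta z_1+\theta^2z_2$, let
$$\omega=\beta_k(\theta)^{-1}\beta_k'(\theta)=\sum_{i\ge0}\frac{(-\operatorname{ad}z)^iz'}{(i+1)!}.$$
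Then $|\omega|\le Ca$ and $|\omega'|\le Ca^2$.

The functions $u$, $DQ$ and $\kappa$ are linear in $\omega$. Each of $D^2Q$ and $D\kappa$ is a quadratic form in $\omega$ plus a linear form in $\omega'$. All coefficients are polynomials of bounded degree in $\xi$, $\beta(\theta)$ and $\Gamma^{-1}$, with $\mathrm{poly}(d,K)$ terms and coefficients of size $\mathrm{poly}(d,K)$. So we can choose $P_0$ such that, on $\{Q\le2\Lambda\}$,
$$|DQ|,\ |\kappa|\le P_0a\le\sqrt c,\qquad|D^2Q|,\ |D\kappa|\le P_0^2a^2\le c.$$

*Positivity.* Set
$$t=1-\varepsilon+c\theta^2-Q/\Lambda,\qquad H=(D+\kappa)^2(t_+^3),$$
with $H=0$ where $t\le0$. The function $t_+^3$ is $C^2$. Where $t>0$, we have $t\le1$, $Q<\Lambda$ and
$$H=6t\big(Dt+\tfrac12t\kappa\big)^2+3t^2D^2t+t^3\big(D\kappa-\tfrac12\kappa^2\big).$$
Here $c\le D^2t\le3c$ and $|Dt|\le3\sqrt c$. It follows that
$$0\le t^2\big(3c-\tfrac32c\big)\le H\le6\big(\tfrac72\big)^2c+9c+c\le100c.$$

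*The identity.* Consider the ODE
$$\frac{d\xi_\theta}{d\theta}=u(\theta,\xi_\theta),\qquad\frac{d\ell_\theta}{d\theta}=\kappa(\theta,\xi_\theta).\tag{5.2}$$
Since $|DQ|\le1$, a trajectory that meets $\{t>0\}$ stays in the compact set $\{Q\le2\Lambda\}$. It therefore exists on all of $[-1,1]$. Index these trajectories by $\xi_0$. The value of $\Phi$ is constant along each of them.

Let $\phi$ be the standard normal density and set
$$G(\theta)=t_+^3(\theta,\xi_\theta)\,\phi(\xi_\theta)\det\frac{\partial\xi_\theta}{\partial\xi_0}.$$
By Liouville's formula, the product of the last two factors has logarithmic derivative $\kappa$. Hence $G''=H\,\phi(\xi_\theta)\det(\partial\xi_\theta/\partial\xi_0)$. Taylor's formula gives
$$G(0)+\tfrac12\int_{-1}^1(1-|\theta|)G''(\theta)\,d\theta=\tfrac12G(1)+\tfrac12G(-1).\tag{5.3}$$
Multiply by $f(\Phi)$, integrate over $\xi_0$, and change variables from $\xi_0$ to $\xi_\theta$ in each term. This is (5.1). ∎

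## 6. A positive decomposition of $\mu$

Put $p=32C_1$ and $V(X)=1+\|X\|^p$. We choose four parameters, in the following order.

1. Choose $M\ge4\int V\,d\mu$, using Lemma 6.
2. Choose a power of two $K\ge\max(K_0,\,2^{p+5}M^2)$.
3. Choose $\Lambda\ge2$ such that, whenever $\max_k\|\beta_k\|\le2K^2$,
$$(1+K^{3p/2})\,\mathbb E_\xi[1-\chi_0(\xi,\beta)]\le\frac1{16K}.\tag{6.1}$$
This is possible by Lemma 8, since $1-\chi_0\le\min(1,3Q/\Lambda)$. Let $P_1=\mathrm{poly}(d,K,\Lambda)$ bound $V(\Phi)$ on $\{Q\le\Lambda\}$.
4. For a power of two $n$, put
$$h=\tfrac1n,\quad r=n^{1/(8C_1)},\quad a=(2d)^{C_1}n^{-5/8},\quad c=n^{-9/8},\quad q=2^{p/2}Mn^{-2}.$$
Choose $n$ so large that (6.3) below holds and
$$P_0a\le\sqrt c,\qquad q\le c\le\tfrac12,\qquad300\,KncP_1\,(K+\log_2n+2)\le\tfrac14.\tag{6.2}$$

Since $a/\sqrt c=(2d)^{C_1}n^{-1/16}$ and $nc=n^{-1/8}$, all four parameters can be taken to be $\mathrm{poly}(d)$.

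### Hybrid paths

Divide each block into $n$ *cells* of length $h$, and number the cells $1,\dots,Kn$ in time order. Keep the block bridges on the first $j$ cells and interpolate them linearly on the remaining cells. Let $\beta^{(j)}\in\mathcal B^K$ be the resulting signatures. They are independent of $\xi$.

Let $\sqrt h\,\zeta_j$ be the increment of the block bridge across cell $j$. Let $Y_j$ be the signature of its linear interpolation from the end of cell $j$ to the end of the block. Call cell $j$ *regular* if $|\zeta_j|\le r$ and $\|Y_j\|\le r$. Since $r^p=n^4$, Lemma 6 gives, for $n$ large,
$$\mathbb P(\text{cell }j\text{ is not regular})\le\mathrm{poly}(d)\,n^{-4}\le c.\tag{6.3}$$

Let $I_j$ be the indicator that all cells after $j$ are regular. Put
$$\varepsilon_j=(Kn-j)c,\qquad\rho_j=(1-q)^{Kn-j},\qquad\mu_j=\rho_j\,\mathbb E\big[I_j\,m_{\varepsilon_j}(\beta^{(j)})\big].$$

### Large bridges

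Let $X\sim\mu$ and $b=T_{-x}X$. If $\|b\|>r$, then (3.2) gives
$$V(X)\ge(r/2)^{p/2}=M/q.\tag{6.4}$$
So $\nu(\|b\|>r)\le q$. Let $\nu_g$ be $\nu$ conditioned on $\|b\|\le r$. Then
$$\nu=(1-q)\nu_g+q\nu_*,\qquad\nu_*=\frac{\nu|_{\{\|b\|>r\}}}q+\Big(1-\frac{\nu(\|b\|>r)}q\Big)\nu_g.\tag{6.5}$$
Both $\nu_g$ and $\nu_*$ are probability measures, and $\nu_g$ is invariant under reversal.

### One replacement

Suppose cell $j$ lies in block $k$, and let $b$ be its normalised bridge signature. Then $b$ is independent of the grid values and of the earlier cells. If $X$ is the signature of the block bridge before cell $j$, then
$$\beta_k^{(j-1)}=X\,(\delta_hT_{\zeta_j}e^{e_0})\,Y_j,\qquad\beta_k^{(j)}=X\,(\delta_hT_{\zeta_j}b)\,Y_j=\beta_k^{(j-1)}\exp z(b),$$
with $z$ as in Lemma 7.

Suppose the cell is regular and $\|b\|\le r$. Put
$$z_1=\tfrac12\big(z(b)-z(\bar b)\big),\qquad z_2=\tfrac12\big(z(b)+z(\bar b)\big).$$
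Since $a=(2dr)^{C_1}h^{3/4}$, Lemma 7 gives $|z_1|\le a$ and $|z_2|\le a^2$. So Lemma 9 applies with $\beta=\beta^{(j-1)}$ and $\varepsilon=\varepsilon_{j-1}$. The endpoints $\beta(1)$ and $\beta(-1)$ correspond to inserting $b$ and $\bar b$.

In the definition of $\mu_j$, write $I_j=(I_j-I_{j-1})+I_{j-1}$. Split the second term by (6.5). In its $\nu_g$ part, average over $b$ and $\bar b$ and apply (5.1). This gives
$$\mu_j=\mu_{j-1}+\alpha_j^1+\alpha_j^2+\alpha_j^3,$$
where
$$\begin{aligned}
\alpha_j^1f&=\rho_j\,\mathbb E_{b\sim\nu}\big[(I_j-I_{j-1})\,m_{\varepsilon_j}(\beta^{(j)})f\big],\\
\alpha_j^2f&=q\rho_j\,\mathbb E_{b\sim\nu_*}\big[I_{j-1}\,m_{\varepsilon_j}(\beta^{(j)})f\big],\\
\alpha_j^3f&=\tfrac12\rho_{j-1}\,\mathbb E_{b\sim\nu_g}\big[I_{j-1}\,H(\theta,\xi)\,f(\Phi(\xi,\beta(\theta)))\big].
\end{aligned}$$
The expectations are over all variables, and the subscript gives the law of $b$. All three measures are positive.

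### Removing the cutoff

We have $(\mu-\mu_{Kn})f=\mathbb E[(1-\chi_0)f(\Phi)]$, where the blocks $X_k=T_{\xi_k}\beta_k$ are independent with law $\mu$. Let $\tau$ be the part of this measure on the event $\max_k\|X_k\|\le K$.

Split the rest into measures $\tau_{kl}$, $k\ne l$. Here $k$ and $l$ index the largest and second largest of the norms $\|X_i\|$, with ties broken by index. We have proved
$$\mu=\mu_0+\sum_{j=1}^{Kn}\big(\alpha_j^1+\alpha_j^2+\alpha_j^3\big)+\tau+\sum_{k\ne l}\tau_{kl}.\tag{6.6}$$

## 7. The sampler: proof of Theorem 1

We construct a recursive procedure $\mathcal S$ that either fails or returns a point of $\mathbb G$, with sub-probability law $V\mu/M$. The weight $V$ lets us reach rare large values with few calls.

### What $\mathcal S$ provides

Suppose for now that such a procedure is available.

- To sample $\mu$, call $\mathcal S$, keep its output $X$ with probability $1/V(X)$, and repeat until an output is kept. This takes $M$ calls on average. Applying $T_{-x}$ gives a sample of $\nu$.
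- To sample $\nu_g$, use rejection from $\nu$. This takes at most $2M$ calls on average.
- To sample $\nu_*$, call $\mathcal S$ once. If it returns $X$ with $\|T_{-x}X\|>r$, return $T_{-x}X$ with probability $M/(qV(X))$, which is at most one by (6.4). In every other case return a sample of $\nu_g$. This takes at most $2M+1$ calls on average.

### Sampling one term

We will write $V$ times each term of (6.6) in the form
$$f\longmapsto\mathbb E\big[g(\mathcal Y,\mathcal Z)\,f(\Psi(\mathcal Y,\mathcal Z))\big].$$
The *expensive* variables $\mathcal Y$ are obtained from calls to $\mathcal S$. The *cheap* variables $\mathcal Z$ are independent of $\mathcal Y$ and are sampled directly. The weight satisfies $0\le g\le P=\mathrm{poly}(d)$. Each term is assigned a *budget* $\eta$, with $1/\mathrm{poly}(d)\le\eta<P$, such that
$$\mathbb E\,g(y,\mathcal Z)\le\eta/2\quad\text{for every }y.\tag{7.1}$$

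**Lemma 10.** Under (7.1), one can sample the sub-probability law $\eta^{-1}g\cdot\mathrm{Law}(\mathcal Y,\mathcal Z)$ using one draw of $\mathcal Y$ and, on average, $O(P/\eta)$ draws of $\mathcal Z$.

*Proof.* Draw $\mathcal Y=y$ and put $s=\mathbb Eg(y,\mathcal Z)$. Drawing $\mathcal Z$ and accepting it with probability $g/P$ gives a coin with success probability $s/P$.

Huber's factory [Hu] turns coins of unknown probability $\pi$ into a coin of probability $B\pi$, for $B>1$. It uses $O(B)$ flips on average provided $B\pi\le\frac12$. Take $B=P/\eta$ to get a coin of probability $s/\eta$.

If this coin fails, report failure. Otherwise draw fresh copies of $\mathcal Z$ until one is accepted, and return it with $y$. For $s>0$ this last stage uses $(s/\eta)(P/s)=P/\eta$ draws on average. ∎

We now assign the budgets.

**The term $\mu_0$.** It involves only piecewise linear paths, so it has no expensive variables. The weight is at most $P_1$, and its mean is at most $\int V\,d\mu\le M/4$ by (6.6). Take $\eta=M/2$.

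**The terms $\alpha_j^i$.** The first $j-1$ cells form at most $K-1$ whole blocks and at most $\log_2n$ dyadic subintervals of one further block. The expensive variables are the normalised bridge signatures on these intervals, together with $b$. They require at most $(K+\log_2n+2)M$ calls on average. This merging of cells is what keeps the recursion subcritical.

The cheap variables are $\xi$, $\theta$, and the values of the block bridges at the ends of these intervals and at all later grid points. They determine $I_{j-1}$ and $I_j$. The three weights are bounded by
$$P_1\mathbf 1\{\text{cell }j\text{ is not regular}\},\qquad qP_1,\qquad50cP_1.$$
By (6.2) and (6.3), we may take $\eta=100cP_1$ in each case.

**The term $\tau$.** Here $\beta$ is expensive and $\xi$ is cheap. On the event defining $\tau$, (3.1) and (3.2) give $V(\Phi)\le1+K^{3p/2}$ and $\|\beta_k\|\le2K^2$. By (6.1), we may take $\eta=1/(8K)$.

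**The terms $\tau_{kl}$.** On the event defining $\tau_{kl}$, (3.1) gives
$$\|\Phi\|\le K^{-1/2}\big(\|X_k\|+K\|X_l\|\big).$$
Also $V(X_k)\ge K^p$. Therefore
$$V(\Phi)\le2^pK^{-p/2}V(X_k)+2^pK^{p/2}V(X_l)\le2^{p+1}K^{-p/2}V(X_k)V(X_l).$$
Draw each of $X_k$ and $X_l$ by a single call to $\mathcal S$, and draw the other blocks from $\mu$. Put $g=0$ if either single call fails or the event does not occur. Otherwise the weight is
$$g=\frac{M^2\,V(\Phi)\,(1-\chi_0)}{V(X_k)V(X_l)}\le2^{p+1}M^2K^{-p/2}\le\frac1{16K^3}.$$
Take $\eta=1/(8K^3)$.

Each of $\tau$ and the $\tau_{kl}$ requires at most $KM$ calls on average. Their budgets sum to at most $1/(4K)$.

### The procedure

> **Procedure $\mathcal S$.** Choose each term of (6.6) with probability $\eta/M$, where $\eta$ is its budget, and fail with the remaining probability. Run Lemma 10 for the chosen term, obtaining the expensive variables by recursive calls. On success, return $\Psi(\mathcal Y,\mathcal Z)$.

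By (6.2), the budgets sum to at most $M/2+1/2\le M$. So the procedure is well defined.

Suppose the recursive calls have law $V\mu/M$. Then the output has law $V\mu/M$, by (6.6). The expected work outside the calls is at most some $P_2=\mathrm{poly}(d)$. By (6.2), the expected number of calls is at most
$$\frac{300KncP_1}{M}\,(K+\log_2n+2)M+\frac1{4KM}\,KM\le\frac12.$$

It remains to remove the supposition. Let $\mathcal S_0$ be a cost-free oracle with law $V\mu/M$. Let $\mathcal S_{i+1}$ be the procedure whose calls are answered by $\mathcal S_i$. By induction, every $\mathcal S_i$ has law $V\mu/M$. By Wald's identity, $\mathcal S_i$ has expected cost at most $2P_2$ and makes at most $2^{-i}$ oracle calls on average.

Run $\mathcal S$ and $\mathcal S_i$ with the same randomness. They coincide unless $\mathcal S_i$ calls the oracle, which has probability at most $2^{-i}$. Hence $\mathcal S$ terminates almost surely and has law $V\mu/M$. By Fatou's lemma, its expected cost is at most $2P_2$.

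An exact sample of $\mu$ takes $M$ calls on average. Its expected cost is therefore $\mathrm{poly}(d)$. ∎

## 8. The tree: proof of Theorem 3

The *record* of a successful call consists of the chosen term, its accepted cheap variables, and the records of the calls that supplied its expensive variables. We show how to complete a record to a path without changing its signature.

**Step 1: completion with ideal calls.** Suppose that each recursive call returns a whole path, with law $M^{-1}V(S_{0,1})$ times Wiener measure. The samplers for $\mu,\nu,\nu_g,\nu_*$ then return paths, and (6.5) holds for their path laws.

A *state at stage $j$* consists of $\xi$ and $K$ bridge paths that are linear on the cells after $j$. The formulas of Section 6 define $\mu_j,\alpha_j^1,\alpha_j^2$ as measures on states at stage $j$. They define $\tau$ and $\tau_{kl}$ as measures on states at stage $Kn$.

A sample from $\alpha_j^3$ consists of a state at stage $j-1$, a bridge $b$ and a parameter $\theta$. We put a sample from $\mu_{j-1}$ in the same form by attaching $\theta=0$ and a fresh bridge $b\sim\nu_g$.

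To *advance* such a sample, proceed as follows.

1. Solve (5.2) from $(\theta,\xi)$ to both endpoints $\pm1$.
2. Choose a sign with probabilities proportional to $G(\pm1)$. These are proportional to $t_+^3e^{\ell}$ at the two endpoints, so they are known.
3. Replace $\xi$ by its value at the chosen endpoint. Insert $b$ in cell $j$ if the sign is $+$, and insert its reversal otherwise.

Advancing preserves $\Phi$. Fix the paths and $b$. On each trajectory, the mass supplied by $\mu_{j-1}+\alpha_j^3$ is the left side of (5.3), times $\rho_{j-1}I_{j-1}$. The choice of sign divides it into the two terms on the right side. So advancing sends
$$\mu_{j-1}+\alpha_j^3\quad\text{to}\quad\mu_j-\alpha_j^1-\alpha_j^2,$$
as measures on states.

Advance every term of (6.6) to stage $Kn$. By induction on $j$, their sum becomes $\mu_{Kn}+\tau+\sum\tau_{kl}$. After rescaling to $[0,1]$, this is Wiener measure. Since $\Phi$ is preserved, the identity remains true with the weight $V(\Phi)$.

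Thus completing a call produces a path with law $M^{-1}V(S_{0,1})$ times Wiener measure. Its signature is the output of the call.

**Step 2: completion with records.** The completed path is made of at most $Kn$ dyadic intervals of length at most $1/K$, which we call its *children*. Their increments are known. The normalised bridge on each child comes from one recursive call, possibly reversed.

Completion used only the signatures of these calls. So we can perform it with records in place of paths, and then complete the children in the same way. Assign independent randomness to every node in advance. Chen's identity, $T_v$, $\delta_s$ and reversal then define a value $S_\Delta$ for every dyadic interval $\Delta$.

We claim that, for each $i$, the array $(S_\Delta)_{|\Delta|\ge2^{-i}}$ has the same law as under $M^{-1}V(S_{0,1})$ times Wiener measure. For $i=0$ this was proved in Section 7. For $i\ge1$, the array involves the children only down to relative length $2^{-(i-1)}$. By induction, at that resolution the recursive calls have the same law as the ideal calls. Step 1 then gives the claim.

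Obtain the root record by thinning with probability $1/V$, as in Section 7. The full array then has the law of the dyadic signatures of Brownian motion. Its increments extend continuously to a Brownian motion $W$. Signatures are measurable functions of the path, so the $S_\Delta$ are almost surely the signatures of $W$. This path does not depend on the requests.

**Step 3: cost.** Complete a node only when its interval is first split. At that time, store the signatures of all dyadic intervals between the node and its children. Store with each child its length, increment, orientation and record.

A split needs at most one completion. A completion uses at most $Kn$ fresh samples of $\nu_g$, at most $2Kn$ solutions of (5.2), and $\mathrm{poly}(d)$ further operations. Its fresh randomness is independent of everything revealed before. The conditional expected cost is therefore $\mathrm{poly}(d)$. ∎

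## 9. Proof of Corollary 4

(1) Take an integer $\gamma\ge1/\delta$. The Itô–Taylor scheme of order $\gamma$ with step $h$ has root-mean-square error $O(h^\gamma)$, uniformly over the grid [KP, Theorem 10.6.3]. It uses iterated Itô integrals of length at most $2\gamma$. These are fixed linear combinations of the coordinates of the signature of depth $2\gamma$. By Theorem 1 and scaling, each step has bounded expected cost. Take $h$ of order $\varepsilon^{1/\gamma}$.

(2) Viewing the vector fields as first-order differential operators, the scheme is
$$Y_{k+1}=Y_k+\sum_{1\le|w|\le N}(f_{w_1}\cdots f_{w_{|w|}}\mathrm{id})(Y_k)\,S^w_{t_k,t_{k+1}}.$$
A point $j2^{-i}$ is revealed by at most $i$ splits, and $S_{s,t}=S_{0,s}^{-1}S_{0,t}$. So the tree supplies the exact input for any partition with dyadic points.

Almost surely, $(t,W_t)$ lifts to a geometric $\alpha$-Hölder rough path, and $y$ solves the associated rough differential equation [FV, Chapters 13 and 17]. The deterministic estimate for the step-$N$ Euler scheme [FV, Section 10.3.5] bounds the error by $C\sum_k(t_{k+1}-t_k)^{\alpha(N+1)}$. The constant depends only on $N$, $\alpha$, the vector fields and the rough path norm. In particular, it does not depend on the partition. ∎
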